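\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newcommand{\R}{\mathbb R}
\newcommand{\eps}{\varepsilon}
\newcommand{\cO}{\mathcal O}
\newcommand{\cL}{\mathcal L}
\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}
\newcommand{\cI}{\mathcal I}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cD}{\mathcal D}
\newcommand{\cR}{\mathcal R}
\newcommand{\cS}{\mathcal S}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\ex}{ex}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\numberwithin{equation}{section}
\allowdisplaybreaks

\begin{document}

\title[Analyticity of ruptures]{Analyticity of the Rupture Set for an MEMS Problem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $u$ be a $C^{\frac2{p+1}}$ stationary solution of
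$$\Delta u=u^{-p},\quad p>1,\quad\text{in }\Omega\subset\R^n .$$
We show that, apart from a closed set of dimension at most $n-3$, the rupture set $\{u=0\}$ is a real analytic submanifold of dimension $n-2$. Conversely, every such submanifold is locally a rupture set. As a consequence, rupture curves in $\R^3$ form a locally finite graph.
\end{abstract}

\maketitle

\section{The setting and main results}

We study nonnegative solutions of
\begin{equation}\label{eq}
\Delta u=u^{-p}\quad\text{in }\Omega\subset\R^n,
\end{equation}
where $p>1$ and $n\ge3$. The equation describes the membrane of an electrostatic MEMS device \cite{EGG} and steady thin films \cite{JL}. The set $\{u=0\}$ is where the membrane or the film ruptures. Our aim is to determine its local structure.

A solution is a function $u\in H^1_{loc}$ with $u^{-p}\in L^1_{loc}$ which satisfies \eqref{eq} in distributions. It is \emph{stationary} if
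\[
\int e(u)\dv T-DT(\nabla u,\nabla u)=0,\qquad e(u)=\tfrac12|\nabla u|^2-\tfrac1{p-1}u^{1-p},
\]
for all $T\in C_0^\infty(\Omega,\R^n)$. Put $\alpha=\frac2{p+1}$ and $m=n-2$. Write points as $X=(x,z)\in\R^2\times\R^m$, with polar coordinates $x=re_\theta$. The basic rupture solution is
\[
u_0=\alpha^{-\alpha}r^\alpha ,
\]
and we call its rotations \emph{cylinders}. A blow up of $u$ at a zero $X_0$ is a limit of $\lambda_i^{-\alpha}u(X_0+\lambda_i\,\cdot)$ with $\lambda_i\to0$. Let $\cR$ be the set of zeros at which at least one blow up is a cylinder, and let $\cS=\{u=0\}\setminus\cR$.

\begin{thm}\label{main}
Let $u$ be a $C^\alpha$ stationary solution of \eqref{eq}.
\begin{itemize}
\item $\cR$ is relatively open in $\{u=0\}$, and it is an embedded real analytic submanifold of dimension $n-2$.
\item $\cS$ is closed and $(n-3)$-rectifiable. In particular $\dim_H\cS\le n-3$.
\item Let $\mathbf H$ be the mean curvature vector of $\cR$ and $\nu<\sqrt{3+(1-\alpha)^2}$. For small vectors $x$ normal to $\cR$ at $X$,
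\[
u(X+x)=\alpha^{-\alpha}|x|^\alpha\big(1+\tfrac14\mathbf H(X)\cdot x\big)+O(|x|^\nu),
\]
locally uniformly in $X\in\cR$.
\end{itemize}
\end{thm}

The bound $n-3$ is attained by the solution $c|x'|^\alpha$ on $\R^3\times\R^{n-3}$, $x'\in\R^3$. Nothing more can be said about the local shape of $\cR$ either.

\begin{thm}\label{converse}
Let $M\subset\R^n$ be a real analytic submanifold of dimension $n-2$. Near each of its points, $M$ is the rupture set of a $C^\alpha$ stationary solution with $\cS=\emptyset$.
\end{thm}

Theorem \ref{main} rests on an $\eps$-regularity theorem. Here $\Theta$ is the density given by the monotonicity formula (see Section \ref{tools}), and $\Theta_0=\Theta(0;u_0)$.

\begin{thm}\label{epsreg}
For each $\Lambda$ there are $\delta,\rho_0>0$, depending only on $n,p,\Lambda$, with the following property. Let $u$ be a stationary solution in $B_1$ with
\[
[u]_{C^\alpha(B_1)}\le\Lambda,\qquad \sup_{B_1}|u-u_0|\le\delta,\qquad\Theta(0;u)\ge\Theta_0 .
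\]
Then in $B_{\rho_0}$ the set $\{u=0\}$ coincides with $\cR$ and with the graph $x=h(z)$ of a real analytic function on $\{|z|<\rho_0\}$, with $|\nabla h|\le\frac1{10}$.
\end{thm}

The hypotheses of Theorem \ref{main} are those under which D\'avila, Wang and Wei \cite{DWW} proved $\dim_H\{u=0\}\le n-2$. They also showed that these hypotheses hold for every limit of a bounded sequence of positive solutions. For dimension bounds in larger classes of solutions see \cite{JL,DPP,DP}. Wang and Zhang \cite{WZ} improved the result of \cite{DWW}: the rupture set has locally finite $(n-2)$-dimensional Minkowski content, and its $k$-th stratum is $k$-rectifiable. Such results place the rupture set inside a union of submanifolds, but they allow it to have gaps, as a Cantor set of positive measure does. The main content of Theorem \ref{epsreg} is that a single point of density $\Theta_0$ forces a whole submanifold of ruptures.

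For minimal hypersurfaces the corresponding statement is false. A singular point with a cylindrical tangent cone can be isolated \cite{Sz}, and in smooth metrics the singular set can be any closed subset of the axis \cite{Si2}. Simon's regularity theorem \cite{Si1} assumes that there are no gaps, and the analyticity results of \cite{HR} start from a $C^{1,\alpha}$ stratum. Sz\'ekelyhidi \cite{Sz} proposed that, for Euclidean minimal hypersurfaces with a one dimensional axis, the singular set is locally a point or an analytic curve. Constructions related to Theorem \ref{converse} are given in \cite{MP}. For \eqref{eq}, Guo and Wei \cite{GW2} found infinitely many nonradial homogeneous solutions with an isolated rupture, so $\cS$ has many local models.

As an application we describe ruptures in three dimensions.

\begin{thm}\label{three}
Let $n=3$ and let $u$ be as in Theorem \ref{main}. The set $\mathcal V=\cS\cap\{\Theta\ge\Theta_0\}$ is locally finite. Near each of its points, $\cR$ consists of finitely many disjoint analytic arcs ending at that point. All other points of $\cS$ are isolated zeros of $u$.
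\end{thm}

We do not know whether isolated zeros can accumulate at a point of $\mathcal V$.

The proof exploits the instability of $u_0$. A Jacobi field of $u_0$ which is independent of $\theta$ behaves near the axis like $2\re(a(z)r^{i\omega})$, where $\omega=\alpha\sqrt p$, and the coefficient $a$ records the opening of the rupture. Stationarity imposes a quadratic identity on $a$. Roughly, if $|a|$ grows at the rate $N$, then $a$ must oscillate with frequency at least $\sqrt p\,N$. On the other hand, a Phragm\'en--Lindel\"of argument in complex $z$ shows that the relevant frequencies are at most $KN$, for any $K>1$. Since $p>1$, this gives $a=0$.

Several ingredients are borrowed. The blow up scheme and the estimate \eqref{simon} follow Simon \cite{Si1}, and the function spaces are in the spirit of Mazzeo \cite{Ma}. Fitting a different regular solution on each ball goes back to Almgren's center manifold; compare \cite{BDF}. For analytic continuation we use Angenent's parameter trick \cite{Ang} and Zerner's sweeping argument \cite{Ze}. Our local holomorphic pieces play the role of a pseudoanalytic extension \cite{Dy}.

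Section \ref{tools} collects preliminaries. Section \ref{models} constructs the comparison functions, and Section \ref{conv} derives the quadratic identity. Theorem \ref{epsreg} is proved in Sections \ref{decay} and \ref{uc}, and the other theorems in Section \ref{final}. The Appendix contains the Liouville theorems that we need.

\section{Some tools}\label{tools}

From now on all solutions are stationary with $[u]_{C^\alpha}\le\Lambda$, and constants may depend on $n,p,\Lambda$. Put $q=m+2\alpha$. We use the following facts from \cite[Sections 3--5]{DWW}.
\begin{enumerate}
\item If $B_{2\rho}$ lies in the domain, then $\int_{B_\rho}|\nabla u|^2+u^{1-p}+\rho^\alpha u^{-p}\le C\rho^q$.
\item A locally bounded sequence has a subsequence converging to a stationary solution, locally uniformly and in $H^1_{loc}$. The powers $u^{-p}$ and $u^{1-p}$ converge in $L^1_{loc}$.
\item About any center, taken as the origin,
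\[
E(\rho)=\rho^{-q}\int_{B_\rho}e(u)-\frac\alpha2\rho^{-q-1}\int_{\partial B_\rho}u^2
\]
satisfies $E'(\rho)=\rho^{-q-2}\int_{\partial B_\rho}(X\cdot\nabla u-\alpha u)^2$. The density $\Theta=E(0+)$ is upper semicontinuous, and it is finite exactly on $\{u=0\}$.
\item Blow ups are homogeneous stationary solutions with the same density. A homogeneous solution has its largest density at the origin. In the plane it vanishes only there.
\end{enumerate}

Let $Z=T\cdot\nabla-\alpha g$, where the vector field $T$ and the function $g$ are smooth with compact support. Stationarity, and the equation tested with $gu$, give
\begin{equation}\label{I}
\cI_Z(u):=\int \mathsf B(\nabla u,\nabla u)+\mathsf b\,u^{1-p}-\frac\alpha2u^2\Delta g=0,
\end{equation}
where $\mathsf B=(\frac12\dv T+\alpha g)I-(DT)^{\rm sym}$ and $\mathsf b=\alpha g-\frac{\dv T}{p-1}$. For an arbitrary smooth positive function $u$ one has $\cI_Z(u)=\int(\Delta u-u^{-p})Zu$.

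The linearized operator at $u_0$ is
\[
L=L_0+\Delta_z,\qquad L_0=\Delta_x+\omega^2r^{-2},\qquad\omega^2=p\alpha^2=\alpha(2-\alpha).
\]
We always compute it off the axis $\{r=0\}$. On the mode $e^{il\theta}$ the indicial roots of $L_0$ are $\pm i\omega$ for $l=0$, $\pm(1-\alpha)$ for $|l|=1$, and $\pm\sqrt{l^2-\omega^2}$ for $|l|\ge2$. Fix exponents
\[
\max(0,1-2\alpha)<\kappa<1-\alpha,\qquad 2-\alpha<\nu<\sqrt{4-\omega^2}.
\]
Suppose $v$ and $Lv$ are locally $L^2$ in $x$, with values in distributions in $z$. After testing in $z$, variation of constants gives, mode by mode,
\begin{equation}\label{expand}
v=ar^{i\omega}+\bar ar^{-i\omega}-h\cdot\nabla_xu_0+f\cdot e_\theta\,r^{1-\alpha}+O(r),
\end{equation}
and this may be differentiated with $r\partial_r$. We call the distribution $a(z)$ the \emph{datum} of $v$, and $f(z)$ its \emph{force}.

Now let $Z=Y\cdot\nabla_z+g\,r\partial_r+c$, where the coefficients are smooth compactly supported functions of $(r^2,z)$. With $T=(gx,Y)$ define
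\begin{align*}
\cQ_Z(v)=\int&(\tfrac12\dv T-c)|\nabla v|^2-DT(\nabla v,\nabla v)\\
&+\Big(\tfrac12\Delta c+\frac{\omega^2}{r^2}\big(c+g-\tfrac12\dv T\big)\Big)v^2 .
\end{align*}
A dot will denote $r\partial_r$. If both integrals are restricted to $\{r>\eps\}$, then $\cQ_Z(v)-\int Lv\,Zv$ equals
\begin{equation}\label{bdry}
\int_{r=\eps}\Big[\dot v(Y\cdot\nabla_zv+cv)+\frac g2\big(\dot v^2+\omega^2v^2-v_\theta^2-r^2|\nabla_zv|^2\big)-\frac12\dot cv^2\Big]d\theta\,dz .
\end{equation}
If $c=\frac12\dv_zY$ on the axis, then $\cQ_Z$ is continuous for the $L^2$ norms of $v$, $\nabla_zv$ and $r\nabla_xv$.

\begin{lem}\label{flux}
Let $v$ be independent of $\theta$, with $v,\nabla_zv,\dot v,Lv\in L^2_{loc}$. Then $a\in L^2_{loc}$. For its mollifications $a_\eps$, the limit $\mathsf j=\lim\im(\bar a_\eps\nabla a_\eps)$ exists in distributions. If $c=\frac12\dv_zY$ on the axis, then
\[
\cQ_Z(v)-\int Lv\,Zv=4\pi\omega\langle\mathsf j,Y\rangle+4\pi\omega^2\int g|a|^2dz,
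\]
where $Y$ and $g$ are restricted to the axis.
\end{lem}
\begin{proof}
For the mollification $v_\eps$ of $v$ in $z$, the formula follows from \eqref{expand} and \eqref{bdry}. The oscillating terms drop out because $Y\cdot\nabla+\frac12\dv Y$ is skew. Applying the formula to $v_\eps-v_{\eps'}$ with $Y=0$ shows that $a_\eps$ converges in $L^2_{loc}$. The left side converges for every $Y$, and the lemma follows.
\end{proof}

\section{The model solutions}\label{models}

A solution which ruptures along a whole submanifold satisfies two boundary conditions in the mode $l=0$, which is one too many. We therefore compare $u$ with solutions of $\Delta\tilde u=\tilde u^{-p}+G$, where $G$ is an additional harmonic unknown.

Consider triples $\Psi=(H,\psi,\gamma)$. Here $H(r,z)\in\R^2$, $\gamma(r,z)\in\R$, and $\psi(r,\theta,z)$ has no modes $l=\pm1$. To a small triple we associate
\[
\tilde u\big(H(r,z)+re_\theta,z\big)=u_0(r)(1+\psi),\qquad G=r^{-2}u_0\gamma,\qquad h(z)=H(0,z).
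\]
We regard $G$ also as a function of the point $(H+re_\theta,z)$. The \emph{axis} of $\Psi$ is the graph of $h$. Set
\[
\cF(\Psi)=\frac{r^2}{u_0}\Big(\Delta\tilde u-\tilde u^{-p}-G,\ \ r^2(\partial_r^2+\Delta_z)G\Big).
\]
A \emph{model} is a solution of $\cF(\Psi)=0$. The linearization at $0$ is
\[
\cL\Psi=\frac{r^2}{u_0}\Big(Lv_\Psi-G,\ \ r^2(\partial_r^2+\Delta_z)G\Big),\qquad v_\Psi=u_0\psi-H\cdot\nabla_xu_0 .
\]

Let $f_l(r,\xi)$ be the Fourier transform of $f(r,\theta,z)$ in $(\theta,z)$, and put
\[
\|f\|_s=\sum_l\int(\langle\xi\rangle+|l|)^s\Big(\langle\xi\rangle^\kappa\sup_{r\ge0}|f_l|+\sup_{r>0}\frac{|f_l(r,\xi)-f_l(0,\xi)|}{r^\kappa}\Big)d\xi .
\]
The norm $\|\cdot\|=\|\cdot\|_0$ is a Banach algebra norm, up to a constant. With the lists of operators $\partial=(1,\partial_r,\nabla_z)$ and $\cD=(1,r,r\partial_r,\partial_\theta,r\nabla_z)$, define
\[
J\Psi=(\partial H,\ r\partial^2H,\ \cD^2\psi,\ \cD^2\gamma),\qquad\|\Psi\|_s=\|J\Psi\|_s .
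\]
We require that at $r=0$, $\partial_rH=0$, $\gamma=0$, and $\psi$ has only even modes. A \emph{source} is a pair $(f^1,f^2)$, with $f^2$ independent of $\theta$, such that at $r=0$, $f^1$ has only even modes and $f^2=0$.

By the chain rule, $\cF(\Psi)$ is an analytic function of $J\Psi$ and $e_\theta$, in which $H$ enters only through its derivatives. At $r=0$ its first component is computed from $u_0(x-Az)(1+\psi(0,\theta,z_0))$, where $A=\nabla h(z_0)$ and $\theta=\arg(x-Az)$. This function is even in $X$. Hence $\cF$ is an analytic map from small triples to sources.

A \emph{box} is a set $Q=\{r<r_1,\ |z-z_0|<\rho\}$, and $\|\cdot\|_Q$ is the restriction norm. Cutoffs $\chi(r,z)$ are taken independent of $r$ near $r=0$. The commutator $J(\chi\Psi)-\chi J\Psi$ involves only $J'\Psi=(H,r\partial H,r\cD\psi,r\cD\gamma)$, and locally
\begin{equation}\label{comm}
\|J'\Psi\|_s\le C\|\Psi\|_{s-1}.
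\end{equation}
We write $\Psi=\cO(d)$ if, on each smaller box, every derivative of $\Psi$ with respect to $\partial_z,\partial_\theta,r\partial_r$ has norm at most $Cd$. For a function, $\cO(dr^b)$ means that all these derivatives are bounded by $Cdr^b$.

We shall also restrict holomorphic functions of $z$ to the \emph{tilted planes} $z\mapsto z+i(b\cdot z)e$, where $|e|=1$ and $|b|\le k_1<1$. This replaces the symbol $|\xi|^2$ of $-\Delta_z$ by $\zeta^2=\xi'\cdot\xi'$, where $\xi'+ib(e\cdot\xi')=\xi$. Since $|\im\xi'|\le k_1|\re\xi'|$, we have $\re\zeta^2\ge c|\xi|^2$. We take $\re\zeta>0$.

\begin{lem}\label{inverse}
There is a linear map $\cG$ on sources supported in $\{|z|\le3\}$ such that $\|\cG f\|_s\le C_s\|f\|_s$ for all $s$, and $\cL\cG f=f$ in $\{|z|<3\}$. Moreover $\cG\cL\Psi=\Psi$ if $\Psi$ is supported in $\{|z|\le3\}$. The same holds on tilted planes, with constants depending on $k_1$.
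\end{lem}
\begin{proof}
Expand on $(-\pi,\pi)^m$ with frequencies $\xi\in\mathbb Z^m+\frac12e_1$, solve for each $(l,\xi)$, and multiply the sum by a cutoff in $z$. For our compactly supported functions the sum over $\xi$ is comparable to the integral. Since $|\zeta|\asymp\langle\xi\rangle$, we may rescale $r$ so that $|\zeta|=1$. We then have ordinary differential equations whose sources satisfy $|f|\le1$ and $|f-f(0)|\le r^\kappa$. We must show that there is exactly one solution for which $J\Psi$ obeys such bounds, with a uniform constant.

For $|l|\ne1$ the equation is
\begin{equation}\label{ode}
r^2\psi''+(1+2\alpha)r\psi'-(l^2-2\alpha+r^2\zeta^2)\psi=f^1+\gamma,
\end{equation}
where $\gamma$ is present only for $l=0$. Let $|l|\ge2$. Kato's inequality and the barrier $(Al^2+r^2)^{-1}$, with $A$ large, give a unique bounded solution, and $|\psi|\le C(l^2+r^2)^{-1}$. Since $(\alpha+\kappa)^2+\omega^2<2$, the barrier $r^\kappa$ gives $|\psi+f^1(0)/(l^2-2\alpha)|\le Cl^{-2}r^\kappa$. The derivatives are bounded by the equation and interpolation.

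For $|l|=1$ the equation is $-\alpha r(H''+\frac{2\alpha-1}rH'-\zeta^2H)=f^1=O(r^\kappa)$. Since $\kappa>1-2\alpha$, the solutions with $H'=O(r^\kappa)$ form a one parameter family. They differ by multiples of the exponentially growing function $r^{1-\alpha}I_{\alpha-1}(\zeta r)$. Exactly one of them is bounded.

For $l=0$, integrate the equation for $G$ inward from infinity. This gives a solution with $|\gamma|\le C\min(r^\kappa,r^{-2})$, unique up to adding $b\,e^{-\zeta r}$ to $G$. The homogeneous solutions of \eqref{ode} behave like $r^{-\alpha\pm i\omega}$ at $0$. So \eqref{ode} has exactly one solution which is bounded near $0$. It is bounded at infinity if and only if $\int_0^\infty(r^{-2}u_0f^1+G)K_{i\omega}(\zeta r)\,r\,dr=0$. This determines $b$, because
\begin{equation}\label{bessel}
\int_0^\infty e^{-\zeta r}K_{i\omega}(\zeta r)\,r\,dr=\tfrac13|\Gamma(2+i\omega)|^2\zeta^{-2}\neq0 .
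\end{equation}
For $|l|\le1$ the bounds follow from variation of constants.
\end{proof}

\begin{lem}\label{weak}
In a box, let $Lv=G$ and $(\partial_r^2+\Delta_z)G=0$, where $G=G(r,z)$. Suppose $v$ and $r^2G$ have norm at most $d$ in $L^2_xH^{-s}_z$, and that the datum and the force of $v$ vanish. Then $(v,G)$ comes from a triple $W=\cO(d)$ with $\cL W=0$. Moreover $v=-h\cdot\nabla_xu_0+\cO(dr^{\alpha+\kappa})$ with $h$ smooth.
\end{lem}
\begin{proof}
Integrating $G_{rr}=-\Delta_zG$ inward several times shows that $G$ is bounded in $r$, with values in some $H^{-s'}_{loc}$. Apply \eqref{expand} to the Fourier coefficients of $\chi v$. Since $\alpha+\kappa<1$, the corresponding triple satisfies $\|\chi W\|_{-s''}\le Cd$ for some $s''$. Lemma \ref{inverse} and \eqref{comm} give $\|\chi W\|_{t+1}\le C\|\chi'W\|_t$ for nested cutoffs and all $t$. Further derivatives $r\partial_r$ are bounded by the equation. At $r=0$ the even function $\psi$ solves $\psi_{\theta\theta}+2\alpha\psi=0$, so it vanishes.
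\end{proof}

Since $p>1$, we can fix numbers $k,k_0,k_1,K$ with
\[
0<k<k_0<k_1<1,\qquad k^{-2}<K<\min(2,\sqrt p).
\]

\begin{prop}\label{stab}
There are $R\ge2$ and $\delta_0,\eps_0>0$ with the following property. Let $\Psi,\Psi'$ be models of norm at most $\delta_0$ in $Q_R=\{r<R,\ |z|<1\}$. Let $d$ be either of the numbers
\[
\|\Psi-\Psi'\|_{Q_R},\qquad \|\tilde u-\tilde u'\|_{L^2}+\sup|G|+\sup|G'|,
\]
where the $L^2$ norm is taken over the common domain.
\begin{enumerate}
\item $\Psi-\Psi'=\cO(d)$. On smaller boxes $G-G'$ is smooth up to $r=0$, and each of its derivatives is bounded by $Cd$.
\item The functions $h$ and $G(0,\cdot)$ of both models extend holomorphically to the $\eps_0$-neighborhood of $\{iy:y\in\R^m,\ |y|\le k_0\}$. There they differ by at most $Cd$.
\end{enumerate}
Statement (2) also holds for solutions of $\cL W=0$, with the bound $C\|W\|_{Q_R}$.
\end{prop}
\begin{proof}
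\emph{Step 1: the first choice of $d$.} The difference $W=\Psi-\Psi'$ solves $\cL W+A\cdot JW=0$ with $\|A\|\le C\delta_0$. So Lemma \ref{inverse} gives $\|\chi W\|\le C\|\chi'J'W\|$. The system is invariant under translations in $z$, rotations in $x$, and dilations. If $W$ is a difference quotient of $\Psi$ along one of these groups, then $J'W$ is controlled by $J\Psi$. This gives one derivative. Differentiating the system along the same groups and using the algebra property, we obtain $\Psi=\cO(\delta_0)$ and $\Psi-\Psi'=\cO(d)$ by induction. Integrating $G_{rr}=-\Delta_zG$ inward gives the assertion on $G$.

\emph{Step 2: the second choice of $d$.} Let $[W]_{z,\sigma}$ be the norm of $W$ on the box of height and radius $\sigma$ about $z$, rescaled to unit size. Take $B_{8\sigma}(z)\subset B_1$. The rescaled models have norm $O(\delta_0)$ after constants are subtracted from $H,H'$. So $[W]_{z,\sigma}\le C/\sigma$. Given $\eps>0$, we claim that for small $\delta_0$
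\begin{equation}\label{absorb}
[W]_{z,\sigma}\le\eps\sup_{|z'-z|\le2\sigma}[W]_{z',\sigma/4}+C_\eps\sigma^{-n-1}d .
\end{equation}
This is trivial if $d\ge c_\eps\sigma^n$. Otherwise the rescaled functions are as close in $L^2$ as we wish. So are their axes, because $\tilde u\asymp|x-h|^\alpha$. Off the axis, $H$ is a nondegenerate solution of
\begin{equation}\label{gauge}
\int_0^{2\pi}\tilde u(H+re_\theta,z)\,e_\theta\,d\theta=0 .
\end{equation}
Hence interior estimates for $\tilde u-\tilde u'$ bound each derivative of the rescaled $W$ on $\{r>\eps'\}$ by $C_{\eps'}\sigma^{-n}d$.

Write $W=W_1+W_2$ with $W_1=\cG(\chi\cL W)$. Then $\|W_1\|\le C\delta_0[W]_{z,2\sigma}$, and Lemma \ref{weak} applies to $W_2$ where $\chi=1$. The set $\{r<\eps'\}$ contributes at most $C\eps'^\alpha[W]_{z,2\sigma}$ to the $L^2$ norms in that lemma. Covering the larger box by small boxes and a region away from the axis gives \eqref{absorb}. Multiply \eqref{absorb} by $\sigma^{n+1}$, take the supremum over $z$ and $\sigma$, and absorb. Together with Step 1 this proves (1).

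\emph{Step 3: local continuation.} Consider a small solution on $Q_{R'}$, $R'\ge2$, in a real or tilted plane, and extend it to a small triple. Let $\chi=\chi_1(r/R')\chi_2(z)$ be a cutoff in $Q_{R'}$ which equals $1$ on the half box. For small $\lambda\in\R^m$ put $\Psi_\lambda=\Psi(r,\theta,z+\lambda\chi)$. The chain rule gives $\cF_\lambda(\Psi_\lambda)=\cF(\Psi)$, where $\cF_\lambda$ is obtained from $\cF$ by replacing $J$ with $(I+A_\lambda)J$. The matrix $A_\lambda$ is holomorphic in $\lambda$, and $\|A_\lambda\|\le C|\lambda|$ with $C$ independent of $R'$.

By Step 1, $\Psi_\lambda-\Psi$ is a small triple. It is a fixed point of
\[
W\mapsto\cG\big[\chi_3(z)\big(\cL W-\cF_\lambda(\Psi+W)+\cF(\Psi)\big)\big],
\]
where $\chi_3$ is a cutoff equal to $1$ on $B_1$. This map is a contraction for complex $|\lambda|\le2\eps_1$, with $\eps_1$ independent of $R'$. Its fixed point is holomorphic in $\lambda$ and Lipschitz in $\Psi$. So on $\{r<R'/2\}$, $\Psi$ extends to the complex ball $\{|z|<2\eps_1\}$, with Lipschitz dependence. By Cauchy's estimates, its restrictions to small tilted discs in this ball are again solutions, with norm at most $C\|\Psi\|$.

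\emph{Step 4: sweeping.} Fix a unit vector $e$. Choose a smooth function $\varphi$ with $|\nabla\varphi|\le k_1$, $\varphi(0)>k_0$, and $\{\varphi\ge0\}$ compact in $B_1$. By Step 3, $\Psi$ extends to a complex neighborhood of $\{\varphi\ge0\}$, of some width $\eps_2$. Fix $\varrho<\eps_2/4$ with $\varrho\sup|D^2\varphi|\le\eps_1/4$.

Suppose $\Psi$ has been continued along vertical segments to all points $z+iye$ with $0\le y\le\varphi(z)-t$, where $t\ge\eps_1\varrho/4$. Let $\eps_2/2\le y_0\le\varphi(z_0)-t+\eps_1\varrho/4$. The tilted disc
\[
y=y_0-\eps_1\varrho/2+\nabla\varphi(z_0)\cdot(z-z_0),\qquad|z-z_0|<\varrho,
\]
lies in the region already reached. Step 3 on this disc continues $\Psi$ to the ball of radius $\eps_1\varrho$ about $z_0+iy_0e$. So we can lower $t$ by $\eps_1\varrho/4$, at the price of halving the height of the box and multiplying the bounds by a constant. The number of steps needed to reach $t=0$ does not depend on $R$. Choose $R$ large, and then $\delta_0$ small. This proves (2). The linear case is identical.
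\end{proof}

Statement (1) is local, so it holds in boxes of any shape. The same is true of the next lemma.

\begin{lem}\label{correct}
If $\|\Psi\|_Q$ and $d=\|\cF(\Psi)\|_Q$ are small, then on a smaller box there is a model $\Psi'$ with $\|\Psi'-\Psi\|\le Cd$.
\end{lem}
\begin{proof}
Rescale $Q$ to unit radius and put $\mathcal N=\cF-\cL$. Take $\Psi'=\Psi+W$, where $W$ is the fixed point of $W\mapsto-\cG[\chi\cF(\Psi)+\chi_3(\mathcal N(\Psi+W)-\mathcal N(\Psi))]$.
\end{proof}

Near the axis of a model we use Fermi coordinates $(x,z)$, with respect to a smooth orthonormal normal frame. The vector fields tangent to the axis are generated by $\partial_{z_i}$ and $x_a\partial_{x_b}$. The inverse metric is $\sum\partial_{x_a}^2$ plus a quadratic form in tangent fields. The volume density $\mathsf J$ satisfies $\log\mathsf J=\log\mathsf J(0,z)-\mathbf H\cdot x+O(r^2)$.

\begin{lem}\label{fermi}
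A model of norm $\eps\le\delta_0$ satisfies $\tilde u=u_0(1+\frac14\mathbf H\cdot x)+\cO(\eps r^\nu)$ in Fermi coordinates.
\end{lem}
\begin{proof}
The blow up of $\tilde u$ at a point of the axis is even, homogeneous, and invariant along the tangent plane. It solves \eqref{eq} off that plane, so it is a cylinder by Lemma \ref{cones}. Hence $\phi=\tilde u-u_0(1+\frac14\mathbf H\cdot x)=\cO(\eps r^{\alpha+\kappa})$.

Modulo tangent fields and their products, $\Delta=\Delta_x-\mathbf H\cdot\nabla_x$. Also $L_0(\frac14u_0\mathbf H\cdot x)=\mathbf H\cdot\nabla_xu_0$. So if $\phi=\cO(\eps r^b)$ with $b\ge\alpha+\kappa$, then $L_0\phi=\cO(\eps r^{b'-2})$ with $b'=\min(\nu,2b-\alpha,b+1)$. There is no indicial root in $[\alpha+\kappa,\nu]$, hence $\phi=\cO(\eps r^{b'})$. Finitely many steps give the lemma.
\end{proof}

\section{The convergence}\label{conv}

Given a solution $u$ and a model $\Psi$, put $w=u-\tilde u$ and $D_i=\partial_{z_i}+\partial_ih\cdot\nabla_x$. The \emph{error} of $\Psi$ is
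\[
\|w\|_{L^2}+\|Dw\|_{L^2}+\sup|G|,
\]
computed on the domain of $\tilde u$. In this section $u_j\to u_0$ uniformly in a box, and $\Psi_j$ are models tending to $0$ on smaller boxes, with errors at most $d_j\to0$. In expressions which involve $w_j$, $r$ is the distance to the axis of $\Psi_j$. We often omit the index $j$.

\begin{thm}\label{blowup}
Along a subsequence the following hold.
\begin{enumerate}
\item $w_j/d_j\to v$ and $r\nabla w_j/d_j\to r\nabla v$ in $L^2_{loc}$. Off the axis $G_j/d_j\to G$, and $Lv=-G$.
\item $d_j^{-2}Dw_j\otimes Dw_j\rightharpoonup\nabla_zv\otimes\nabla_zv+\mu$, where $\mu$ is a measure on the axis with values in nonnegative matrices.
\item The force of $v$ vanishes.
\item Let $a$ and $\mathsf j$ be given by Lemma \ref{flux} for the $\theta$-average of $v$. For $Y\in C_0^\infty(\R^m,\R^m)$ supported in the box, and $g_Y=-\frac1{2\alpha}\dv Y$,
\begin{equation}\label{key}
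4\pi\omega\langle\mathsf j,Y\rangle+4\pi\omega^2\int g_Y|a|^2+\int(g_YI-DY):d\mu=0 .
\end{equation}
\end{enumerate}
\end{thm}

Let $\mathsf R$ and $\mathsf R_1$ be the remainders in the first order Taylor expansions of $u^{-p}$ and $u^{1-p}$ at $\tilde u$. On a ball $B$ of radius $r/10$ at distance $r$ from the axis,
\begin{equation}\label{whitney}
\int_Br^2|\nabla w|^2+r^{2+\alpha}|\mathsf R|+r^2|\mathsf R_1|\le C\int_{2B}w^2+r^4G^2 .
\end{equation}
Indeed, scale to $r=1$. If $\int_{2B}w^2$ is small, the H\"older bound gives $|w|\le\tilde u/2$, and we use Caccioppoli's inequality. Otherwise we use fact (1) of Section \ref{tools}.

\begin{lem}\label{nonconc}
On smaller boxes, $\int r^{\nu-2-\alpha}w_j^2\le Cd_j^2$ for large $j$.
\end{lem}
\begin{proof}
Let $b=(\nu+\alpha)/2$ and choose $1<b_1<b<b_2<1+\alpha$. With $P_s(z)=\{|x-h(z')|<s,\ |z'-z|<s\}$ put
\[
\mathsf e(z,s)^2=s^{-n-2\alpha}\int_{P_s(z)}w^2,\qquad \mathsf t(z,s)^2=s^{2-n-2\alpha}\int_{P_s(z)}|Dw|^2+s^{4-2\alpha}d_j^2 .
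\]
We claim that for each $\vartheta>0$ there is an $A$ such that
\begin{equation}\label{three-ann}
\mathsf e(z,s)\le\vartheta\max_{\lambda=2^i\in[1/A,A]}\min(\lambda^{b_1},\lambda^{b_2})\,\mathsf e(z,\lambda s)+A^n\mathsf t(z,As),
\end{equation}
whenever $j\ge A$ and $P_{As}(z)$ lies in a given smaller box.

If not, take counterexamples with $A\to\infty$, centered at the origin and rescaled to $s=1$. Put $\mathsf e=\mathsf e(0,1)$. Then $\tilde u\to u_0$, and for each fixed dyadic $\lambda$,
\[
\mathsf e(0,\lambda)\le\vartheta^{-1}\mathsf e\max(\lambda^{-b_1},\lambda^{-b_2}),\qquad\mathsf t(0,\lambda)=o(\mathsf e).
\]
If $\mathsf e\to\infty$, the H\"older bound shows that $w/\mathsf e$ tends to a nonzero constant. This is impossible since $b_1>\alpha$. If $\mathsf e$ has a positive limit, then $u$ tends to a stationary solution which is independent of $z$ and different from $u_0$. This contradicts Lemma \ref{planar}.

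If $\mathsf e\to0$, then off the axis $w/\mathsf e$ tends to a solution $v(x)$ of $L_0v=0$. No indicial root has real part in $[\alpha-b_2,\alpha-b_1]$, so $v=0$. Poincar\'e's inequality along the fields $D_i$ gives
\[
\mathsf e^{-2}\int_{P_1\cap\{|x-h|<\lambda\}}w^2\le C\lambda^{2+2\alpha-2b_2}+o(1).
\]
For small $\lambda$ this contradicts the definition of $\mathsf e$. So \eqref{three-ann} holds.

The sum of $s^{2b}\mathsf e(z,s)^2$ over small dyadic $s$ is finite, because $\mathsf e(z,s)\le Cs^{-\alpha}$. Square \eqref{three-ann}, multiply by $s^{2b}$ and sum. For small $\vartheta$ the first term is absorbed, except for finitely many top scales. Integration in $z$ finishes the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{blowup}]
Statements (1) and (2) follow from interior estimates, \eqref{whitney} and Lemma \ref{nonconc}.

\emph{The test fields.} Let $Y(z)\in\R^m$ and $\Xi(z)\in\R^2$ be smooth with compact support. In Fermi coordinates take
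\[
T=Y\cdot\nabla_z+\big(\Xi+g_0x+2(g_1\cdot x)x-r^2g_1\big)\cdot\nabla_x,\qquad g=g_0+2g_1\cdot x,
\]
and multiply both by a cutoff in $r$. Choose first $g_0(z)\in\R$ and then $g_1(z)\in\R^2$ so that
\begin{equation}\label{adapt}
2\alpha g+\dv_zY+T(\log\mathsf J)=O(r^2).
\end{equation}
Then $\dv T=(2-2\alpha)g+O(r^2)$, so $\mathsf b=O(r^2)$ in \eqref{I}. In each normal plane $T$ is conformal with factor $g$. Hence $\mathsf B$ is a sum of products of two vector fields, at least one of which is tangent. If $\Xi=0$, both are tangent. As $j\to\infty$, $g_0\to g_Y$ and $g_1\to0$ smoothly.

We have $\cI_Z(\tilde u)=\int G_jZ\tilde u$. Indeed, in the flux through $\{r=\eps\}$ the leading term is a multiple of $\Xi\cdot e_\theta$ and integrates to zero. The rest is $O(\eps^{2\alpha-1+\kappa})$. Therefore \eqref{I} reads
\begin{equation}\label{taylor}
\int G_jZ\tilde u+\int\mathsf Mw+\cI^{(2)}=0,\qquad \cI^{(2)}=\int\mathsf B(\nabla w,\nabla w)+\mathsf b\,\mathsf R_1-\frac\alpha2w^2\Delta g ,
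\end{equation}
where $\mathsf M=-2\dv(\mathsf B\nabla\tilde u)+(1-p)\mathsf b\tilde u^{-p}-\alpha\tilde u\Delta g=O(r^{\alpha-1})$. For $\phi$ supported off the axis,
\begin{equation}\label{firstvar}
\int\mathsf M\phi=\int(\Delta\phi+p\tilde u^{-p-1}\phi)Z\tilde u+G_jZ\phi .
\end{equation}

\emph{Proof of (3).} Take $Y=0$. Since $\nabla w_j\to0$ in $L^2_{loc}$, we have $|\cI^{(2)}|\le Cd_j\|\nabla w_j\|_{L^2}+Cd_j^2=o(d_j)$. Divide \eqref{taylor} by $d_j$. In the limit, $\int vL(Zu_0)-Lv\,Zu_0=0$, where $Zu_0=\Xi\cdot\nabla_xu_0$ near the axis. By Green's formula and \eqref{expand}, $\langle f,\Xi\rangle=0$.

\emph{Proof of (4).} Take $\Xi=0$. Now \eqref{adapt} gives $T(\mathbf H\cdot x)=4\alpha g_1\cdot x+O(r^2)$. Also $Zu_0=-\alpha(g_1\cdot x)u_0$. So Lemma \ref{fermi} yields $Z\tilde u=\cO(o(1)r^\nu)$. By cutting off near the axis we may thus take $\phi=w$ in \eqref{firstvar}. Since $\Delta w+p\tilde u^{-p-1}w=\mathsf R-G_j$, \eqref{taylor} becomes
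\[
\cI^{(2)}+\int G_jZw=-\int\mathsf R\,Z\tilde u=o(d_j^2).
\]
The last step uses \eqref{whitney} and Lemma \ref{nonconc}. Divide by $d_j^2$ and use (1) and (2). We obtain
\[
\cQ_Z(v)-\int Lv\,Zv+\int(g_YI-DY):d\mu=0,
\]
where now $Z=Y\cdot\nabla_z+g_Y(r\partial_r-\alpha)$ near the axis.

The $\theta$-average of $v$ and the remainder $v_\perp$ contribute separately. By (3), Lemma \ref{weak} applies to $v_\perp$. So for $v_\perp$ the integral \eqref{bdry} equals $c\,\eps^{2\alpha-2}+o(1)$. It has a finite limit, hence $c=0$ and $v_\perp$ contributes nothing. Lemma \ref{flux} now gives \eqref{key}.
\end{proof}

The pair $(a,\mu)$ does not depend on the choice of models.

\begin{lem}\label{change}
Let $\Psi_j'$ be models with $\Psi_j'-\Psi_j=\cO(d_j)$. Then their errors on smaller boxes are $O(d_j)$. Along a subsequence, $(\Psi_j'-\Psi_j)/d_j$ tends off the axis to a triple $W$, and
\[
(w_j-w_j')/d_j\to v_W,\qquad(Dw_j-D'w_j')/d_j\to\nabla_zv_W\qquad\text{in }L^2_{loc}.
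\]
In particular both sequences give the same $a$ and $\mu$.
\end{lem}
\begin{proof}
Write $\tilde u(x,z)=U(x-h(z),z)$, so that $D\tilde u=\nabla_zU$. For $i=0,1$ we have $|\nabla_x\nabla_z^iU|\le Cr^{\alpha-1}$ and $|\nabla_z^i(U-U')|\le Cd_jr^\alpha$. Hence $(\tilde u-\tilde u')/d_j$ and $(D\tilde u-D'\tilde u')/d_j$ are uniformly square integrable. Also $(D-D')u_j/d_j=d_j^{-1}\nabla(h-h')\cdot\nabla_xu_j$ converges in $L^2_{loc}$. This gives the convergence. The datum of $v_W$ is zero.
\end{proof}

\section{The decay estimate}\label{decay}

\begin{prop}\label{rate}
There is $\beta\in(0,1)$ such that, given $\eps>0$, the following holds for small $\delta$. Under the hypotheses of Theorem \ref{epsreg}, and after a rotation $\eps$-close to the identity,
\begin{equation}\label{eqrate}
|u-u_0|\le\eps|X|^{\alpha+\beta}\quad\text{in }B_{1/20}.
\end{equation}
\end{prop}
\begin{proof}
Let $\varphi(\rho)$, $\rho=|X|$, be a nonincreasing cutoff in $B_{3/4}$, equal to $1$ on $B_{1/2}$, with $\varphi'^2\le C\varphi$. Put $Z=-\frac\varphi{2\alpha}(r\partial_r-\alpha)$ and
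\[
\mathcal J(u)=\int\varphi\,e(u)+\frac\alpha2\int\frac{\varphi'}\rho u^2+\cI_Z(u).
\]
For a stationary solution, $\mathcal J(u)=\int|\varphi'|\rho^qE(\rho)\,d\rho$. The gradient terms of $\mathcal J$ add up to
\[
-\frac1{2\alpha}\Big(\varphi|\nabla_zu|^2+\tfrac12\dot\varphi|\nabla u|^2-\dot u\,\nabla\varphi\cdot\nabla u\Big).
\]
Here $\dot\varphi=O(r^2)$, and the coefficient of $u^{1-p}$ is also $O(r^2)$. The first variation of $\mathcal J$ at $u_0$ vanishes, because $u_0$ is homogeneous and $Zu_0=0$. Expand at $u_0$, and use $E\ge\Theta_0$, Young's inequality and \eqref{whitney}. After scaling,
\begin{equation}\label{simon}
E(\rho/2)-\Theta_0+\rho^{-q}\int_{B_{\rho/2}}|\nabla_zu|^2\le C\rho^{-q-2}\int_{B_\rho}(u-u_0)^2 .
\end{equation}

Let $\ex(\rho)^2$ be the minimum of $\rho^{-q-2}\int_{B_\rho}(u-u_1)^2$ over all cylinders $u_1$. We claim that, whenever $\ex(\rho)$ is small enough,
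\begin{equation}\label{loj}
\ex(\rho)^2\le C\big(E(4\rho)-E(\rho/2)\big).
\end{equation}
Otherwise there are solutions $u_j$, with $\rho=1$ and best cylinder $u_0$, such that $d_j=\ex(1)\to0$ and $E(4)-E(1/2)=o(d_j^2)$. Integration along rays gives $\|u_j-u_0\|_{L^2(B_4)}\le Cd_j$. By \eqref{simon}, Theorem \ref{blowup} applies locally in $B_2$ with $\Psi_j=0$. The limit $v$ has norm $1$ in $L^2(B_1)$, and is orthogonal there to all functions $(Az)\cdot\nabla_xu_0$. It is homogeneous of degree $\alpha$ outside $B_{1/2}$, hence everywhere, by analyticity off the axis.

By Lemma \ref{weak}, $v_\perp=-h\cdot\nabla_xu_0+O(r^{\alpha+\kappa})$ with $h$ smooth. Homogeneity forces $h$ to be linear and the remainder to vanish. So $v_\perp=0$. We compute the quadratic part of $\mathcal J$ on $v$ by \eqref{bdry}, mollifying in $z$ as in Lemma \ref{flux}. The boundary terms $v\dot v$ cancel, and
\begin{align*}
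0\le\lim\frac{\mathcal J(u_j)-\mathcal J(u_0)}{d_j^2}={}&-\frac12\int\frac{\varphi'}\rho\,v\,(X\cdot\nabla v-\alpha v)\\
&-\frac1{2\alpha}\int\varphi\,\big(4\pi\omega^2|a|^2dz+d\tr\mu\big).
\end{align*}
The first integral is zero, so $a=0$ near the origin. Lemma \ref{weak} and homogeneity give $v=0$. This contradiction proves \eqref{loj}.

If $\delta$ is small, so are $E(1/2)-\Theta_0$ and $\ex(1/8)$. By \eqref{loj} and continuity, $\ex(\rho)$ stays small for all $\rho\le1/8$. Then \eqref{simon} and \eqref{loj} give $E(\rho/2)-\Theta_0\le C(E(4\rho)-E(\rho/2))$. Hence $E(\rho)-\Theta_0$ and $\ex(\rho)$ are bounded by a small multiple of a fixed power of $\rho$. The best cylinders converge at such a rate as well. Interpolation with the H\"older bound gives \eqref{eqrate}.
\end{proof}

\section{The unique continuation}\label{uc}

After a fixed dilation we may assume that \eqref{eqrate} holds in $B_{20R}$. For $|z|\le1$ let $c(z)$ be a minimum point of $u(\cdot,z)$ on $\{|x|\le1\}$. Then $|c(z)|^\alpha\le C\eps|z|^{\alpha+\beta}$. For a ball $B=B_\rho(z)\subset\R^m$ with $|z|\le1$ and $\rho\le3$, define
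\[
u_B(X)=\rho^{-\alpha}u\big((c(z),z)+\rho X\big),\qquad F(z,\rho)=\sup_{B_{4R}}|u_B-u_0|,\qquad s(B)=|z|+\rho/k .
\]
Let $d(B)$ be the infimum of the errors, with respect to $u_B$, of all models of norm at most $\delta_0$ in $Q_R$. From \eqref{eqrate},
\begin{equation}\label{Fsmall}
F(z,\rho)\le C\eps\rho^{-\alpha}(|z|+\rho)^{\alpha+\beta}.
\end{equation}

For $\tau\ge1$, $s_*\in[\frac12,1]$ and a small $\eta>0$ we use the concave weight
\[
\phi(s)=\beta\log(s/s_*)+\tau(s^\eta-s_*^\eta),\qquad N(s)=\phi'(s).
\]
Call $B$ \emph{admissible} if $|z|\le s_*$ and $\rho N(s(B))\ge\beta/7$. Since $sN(s)$ increases, larger concentric balls are then admissible too.

\begin{prop}\label{carleman}
There are $\eta,\delta_1>0$, independent of $\tau$ and $s_*$, with the following property. If $\eps\le\delta_1$, and $F\le\delta_1$ on all admissible balls, then $d(B)\le e^{\phi(s(B))}$ for all admissible balls.
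\end{prop}
\begin{proof}
Suppose the statement fails for a sequence $u_j,\tau_j,s_{*j}$ with $\eta_j\to0$ and $\delta_{1j}\to0$. Let $M=M_j>1$ be the supremum of $d(B)e^{-\phi(s(B))}$ over admissible balls. It is finite. Indeed $s(B)\le C\tau\rho$, so for small $s(B)$ the model $u_0$ gives $d(B)\le C_\tau s(B)^\beta$, by \eqref{eqrate} and \eqref{simon}.

By compactness and the trivial model, $d(B)\to0$ uniformly. Choose an admissible ball $B_j=B_{\rho_j}(z_j)$ such that, with $s_j=s(B_j)$,
\[
d_j:=Me^{\phi(s_j)}\le2d(B_j)\to0 .
\]
Put $N_j=N(s_j)$. By concavity,
\begin{equation}\label{deep}
N_j(s_*-s_j)\ge-\phi(s_j)\to\infty .
\end{equation}

For each admissible $B$ fix a model $\Psi_B$ whose error is at most $2Me^{\phi(s(B))}$ and is uniformly $o(1)$. By Proposition \ref{stab}, these models tend to $0$ on smaller boxes. Moreover $|c(z')-c(z)|=o(\rho)$ for $|z'-z|\le2\rho$. To see this, descend through the scales from $3$ to $\rho$, using at each step the smallness of $F$ and the inequality $u(c(z'),z')\le u(c(z),z')$. So Proposition \ref{stab} compares the models of overlapping balls of comparable size. Let $g_B$ be the trace $G(0,\cdot)$ of $\Psi_B$ in the original variables, which brings in a factor $\rho^{\alpha-2}$.

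\medskip
\emph{Step 1: $N_j\rho_j$ is bounded.} Suppose $N_j\rho_j\to\infty$, and let $\eps'=(1/k-1)/4$. The balls $B_{\eps'\rho_j}(z')$ with $|z'-z_j|\le(1+\eps')\rho_j$ are admissible and have $s\le s_j-\eps'\rho_j$. So their models have errors at most $d_j'=2d_je^{-\eps'N_j\rho_j}$.

Rescale $B_j$ to unit size, and cover a slightly larger ball by a bounded number of these balls. Away from the axis, represent $u$ itself by a triple with $\gamma=0$, using \eqref{gauge}. On overlaps all these triples differ by $\cO(d_j')$. Gluing them by a partition of unity in $(r,z)$ gives a triple $\Psi\to0$ with $\|\cF(\Psi)\|\le Cd_j'$. By Lemmas \ref{correct} and \ref{change}, $d(B_j)\le Cd_j'=o(d_j)$. This is a contradiction.

\medskip
\emph{Step 2: a complex bound.} Let $\zeta=z+iye\ne0$, with $|e|=1$ and $y\ge0$. Put
\[
\varrho=(|z|^2+y^2)^{1/2},\qquad S=y/\varrho,\qquad\hat s=\varrho\,e^{K'(S-S^2/4)},
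\]
where $K'=K$ if $z$ is a multiple of $e$, and $K'=9$ otherwise. Let $B(\zeta)$ be the ball about $z$ of radius $\rho(\zeta)=y/k+\beta/N(\varrho)$. If $\hat s\le s_*$, it is admissible, because $\rho(\zeta)\le3\varrho$ and $s(B(\zeta))\le7\varrho$. We claim that in this case
\begin{equation}\label{PL}
|g_{B(\zeta)}(\zeta)|\le CMN(\varrho)^{2-\alpha}e^{\phi(\hat s)} .
\end{equation}

We work in the half plane $\{z'+(t+iy)e:y\ge0\}$, where $z'\perp e$ is fixed. With $\Gamma=yN(\varrho)$ put
\[
\Phi=\phi(\hat s)+(2-\alpha)\log N(\varrho)-\frac1{1+\Gamma}.
\]
In the variables $(t,y)$, and for $0<b\le1$,
\[
\Delta\log\varrho=\frac{2|z'|^2}{\varrho^4},\qquad\Delta(y\varrho^{-b})\le-b(2-b)y\varrho^{-b-2},\qquad\partial_y(y\varrho^{-b})\ge(1-S^2)\varrho^{-b}.
\]
Hence $\Delta(S-S^2/4)\le-\frac14\varrho^{-2}$ and $\Delta\log\hat s\le-\frac14\varrho^{-2}$. As a function of $\log s$, $\phi$ has derivative $sN\ge\beta$ and second derivative at most $\eta sN$. Also $\Delta\log N(\varrho)\le\eta^2\varrho^{-2}$. So for small $\eta$ the sum of the first two terms of $\Phi$ is superharmonic. The last term gives
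\begin{equation}\label{super}
\Delta\Phi\le-\frac c{y^2(1+\Gamma)}\qquad\text{wherever $\Gamma$ is bounded below.}
\end{equation}
Since $\hat s\ge|z|+K'y$ and $K'>k^{-2}$, concavity gives
\begin{equation}\label{gap}
\phi(s(B(\zeta)))\le\phi(\hat s)-c\Gamma+C .
\end{equation}

Let $M'$ be the supremum of $|g_{B(\zeta)}(\zeta)|e^{-\Phi}/M$ over the points of the half plane with $\hat s\le s_*$. It is finite, as we see by comparison with $u_0$ near the origin. Suppose $M'$ is large. Take a point $\zeta_0$ at which it is nearly attained, and put $g=g_{B(\zeta_0)}$ and $\rho=\rho(\zeta_0)$. Let $\eps'$ be a small constant. At points of the half plane within distance $6\eps'\rho$ of $\zeta_0$, Proposition \ref{stab}(2) and \eqref{gap} give
\begin{equation}\label{near}
|g|\le Me^\Phi\big(M'+Ce^{-c\Gamma}\big).
\end{equation}
At points with $\hat s>s_*$ we use instead the trivial bound $|g|\le C\rho^{\alpha-2}\le Ce^\Phi$.

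If $y(\zeta_0)<2\eps'\rho$, consider the half disc of radius $4\eps'\rho$ about $\re\zeta_0$. There $\Phi$ has bounded oscillation. On the diameter $|g|\le CMe^\Phi$, because the error of a model includes $\sup|G|$. The two constants theorem gives $M'\le CM'^{1-c}$.

If $y(\zeta_0)\ge2\eps'\rho$, apply the mean value inequality to $\log|g|$ on the disc of radius $\eps'\rho$ about $\zeta_0$. Since $\Gamma$ is bounded for fixed $j$, we may assume that the defect from the supremum is much smaller than $1/(1+\Gamma)$. Then \eqref{super} and \eqref{near} give $c/(1+\Gamma)\le Ce^{-c\Gamma}/M'$. In both cases $M'\le C$, which is \eqref{PL}.

\medskip
\emph{Step 3: the limit.} There are two cases.

{\bf Case 1.} $s_jN_j\to\sigma\in[\beta,\infty)$. Then $s_j\to0$ by \eqref{deep}. Rescale by $s_j$ about the origin. Since $\eta_j\to0$, we have $\phi(\lambda s_j)-\phi(s_j)\to\sigma\log\lambda$. In the new variables we consider all balls $B_\rho(0)$. Their models have errors at most $Cd_j\rho^\sigma$ for large $j$.

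{\bf Case 2.} $s_jN_j\to\infty$. Rescale by $1/N_j$ about $(c(z_j),z_j)$, and choose coordinates in which $z_j/|z_j|\to e_1$. In the new variables we consider all balls $B_\rho(z)$ with $\rho\ge\beta$. Each of them is admissible for large $j$, by \eqref{deep}. Its model has error at most $Cd_je^{z_1+\rho/k}$.

In both cases $B_j$ converges to a ball of finite positive radius. Theorem \ref{blowup} and a diagonal argument give limits $(v_B,G_B)$ for the balls considered. By Lemma \ref{change} they share one pair $(a,\mu)$, which satisfies \eqref{key} on $\R^m$.

By \eqref{PL} and Proposition \ref{stab}(2), the rescaled functions $g_B/d_j$ are bounded on any given compact subset of $\mathbb C^m$, provided $B$ is a large enough ball about the origin. In Case 1 we first bound them on a sphere, and then use the maximum principle. This gives the bound $C\rho^{\alpha-2+\sigma}$ on $\{|\zeta|\le c\rho\}$ for $B=B_\rho(0)$.

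In Case 2, let $B=B_\rho(z)$ with $\rho=y/k+\beta$. Comparison with a large ball shows that $G_B(0,\cdot)$ continues analytically along the segment from $z$ to $z+iye_1$. Apply \eqref{PL} on the complex lines through the old origin, where $K'=K$. In the limit,
\[
|G_B(0,z+iye_1)|\le Ce^{z_1+Ky}.
\]
So Theorem \ref{L1} applies in Case 1, and Theorem \ref{L2} in Case 2. We conclude that $a=0$ and $\mu=0$.

\medskip
\emph{Step 4: a better model.} Take $B$ very large. By the complex bound and boundary regularity for harmonic functions, $G_j/d_j\to G_B$ uniformly near the box of $B_j$, up to $r=0$. The datum and the force of $v_B$ vanish. So by Lemma \ref{weak}, $(v_B,-G_B)$ comes from a triple $W$ with $\cL W=0$.

Since $\Psi_B\to0$, we have $\|\cF(\Psi_B+d_jW)\|=o(d_j)$. Lemma \ref{correct} gives models $\Psi_j'=\Psi_B+d_jW+o(d_j)$. By Proposition \ref{stab}(1), $\sup|G_j'|=o(d_j)$ near the box of $B_j$. By Lemma \ref{change} and $\mu=0$, also $\|w_j'\|_{L^2}+\|D'w_j'\|_{L^2}=o(d_j)$ there. So $d(B_j)=o(d_j)$, a contradiction.
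\end{proof}

\begin{proof}[Proof of Theorem \ref{epsreg}]
Let $\tau_i=2^i\tau_0$, $s_0=1$ and $s_{i+1}=s_i-3\tau_i^{-1/2}$. Take $\tau_0$ large, so that all $s_i\ge\frac12$. We show by induction that
\begin{equation}\label{induct}
F(z,\rho)\le\frac{\delta_1}2+C\sum_{l<i}\tau_l^{-c}\le\delta_1\qquad\text{for }|z|\le s_i,\quad\tau_i^{-2/\beta}\le\rho\le3 .
\end{equation}
For $i=0$ this follows from \eqref{Fsmall}, if $\eps$ is small depending on $\tau_0$.

Assume \eqref{induct} for $i$, and take $\tau=\tau_i$, $s_*=s_i$. An admissible ball with $\rho\le\tau^{-2/\beta}$ has $|z|\le C\tau\rho$, so $F\le C\eps$ by \eqref{Fsmall}. Thus Proposition \ref{carleman} applies. For $|z|\le s_{i+1}$ it gives $d(B_{\tau^{-1/2}}(z))\le e^{-\eta\sqrt\tau}$.

By the H\"older bound, $u$ is therefore within $Ce^{-c\sqrt\tau}$ of a model on the half box. The axis of this model passes within $Ce^{-c\sqrt\tau}$ of $(c(z),z)$. By Lemma \ref{fermi}, for $(2\tau)^{-2/\beta}\le\rho\le\tau^{-2/\beta}$ all the functions $u_{B_\rho(z)}$ are within $C\tau^{-c}$ of one and the same cylinder. So in this range $F(z,\rho)\le F(z,\tau^{-2/\beta})+C\tau^{-c}$. This closes the induction.

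Proposition \ref{carleman} now gives $d(B_{1/5}(0))\le e^{-\eta\tau_i/10}$ for all $i$. Hence on this ball there are models with errors tending to zero. By Proposition \ref{stab}(1) they converge to a model with $G=0$ and $\tilde u=u$. Its axis is a graph of small slope. By Proposition \ref{stab}(2) it is analytic in a ball of fixed radius, and by Lemma \ref{fermi} it lies in $\cR$.
\end{proof}

\section{Dimension reduction and existence}\label{final}

\begin{proof}[Proof of Theorem \ref{main}]
At a point of $\cR$ we have $\Theta=\Theta_0$, and Theorem \ref{epsreg} applies at some small scale. This gives the first statement. Near such a point $u$ is a model, so the third statement is Lemma \ref{fermi}. Since $\cR$ is relatively open, $\cS$ is closed.

By Lemma \ref{cones}, a blow up which is invariant along an $(n-2)$-dimensional subspace is a cylinder. So at points of $\cS$ no blow up has this invariance. That is, $\cS$ is the $(n-3)$-th stratum of the rupture set. This stratum is $(n-3)$-rectifiable by \cite{WZ}.
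\end{proof}

\begin{proof}[Proof of Theorem \ref{three}]
Let zeros $X_i\ne X_0$ converge to $X_0$. Blow up at $X_0$ with the scales $|X_i-X_0|$. The limit vanishes at a unit vector $e$. Its blow up at $e$ is invariant along $e$, hence is a cylinder. So $\Theta(X_0)\ge\Theta_0$ by fact (4), which proves the last statement.

If in addition $\Theta(X_i)\ge\Theta_0$, then Theorem \ref{epsreg} applies at $X_i$ for large $i$, with axis $e$ and at a scale comparable to $|X_i-X_0|$. Arguing by contradiction, we obtain $c,\rho_1>0$ with the following property. If $0<|X-X_0|\le\rho_1$ and $\Theta(X)\ge\Theta_0$, then $X\in\cR$, and the zero set in $B_{c|X-X_0|}(X)$ is one arc making an angle less than $\pi/4$ with the radial direction. So $\mathcal V$ does not accumulate at $X_0$. Each such arc continues inward to $X_0$ and outward to $\partial B_{\rho_1}(X_0)$. On that sphere the arcs are $c\rho_1$-separated, so there are finitely many.
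\end{proof}

\begin{proof}[Proof of Theorem \ref{converse}]
In analytic Fermi coordinates we look for $u=u_0(1+f)$ with $f$ analytic. With $P=r^2\Delta_x+2\alpha\,x\cdot\nabla_x+2\alpha$, equation \eqref{eq} becomes
\begin{equation}\label{goursat}
Pf=\alpha^2\big((1+f)^{-p}-1+pf\big)-\alpha(x\cdot\nabla_x\log\mathsf J)(1+f)-r^2(\Delta-\Delta_x)f .
\end{equation}
We use the majorants of the Goursat problem \cite{Wa}. Let $\zeta=x_1+ix_2$. The operator $P$ multiplies $\zeta^l\bar\zeta^{l'}$ by $4ll'+2\alpha(l+l'+1)$, which is comparable to $(l+1)(l'+1)$. So $P^{-1}r^2$ is majorized by $C\partial_\zeta^{-1}\partial_{\bar\zeta}^{-1}$.

Put $\Phi(t)=\sum t^l/(l+1)^2$. Define the norm of a power series in $(\zeta,\bar\zeta,z)$ as the least $c$ for which it is majorized by $c\,\Phi(A(\zeta+\bar\zeta)+A_0\sum z_i)$. This is an algebra norm up to a constant, and $P^{-1}$ is bounded. Fix $A_0$ so large that the coefficients of \eqref{goursat} have bounded norm for all $A\ge A_0$. Those which vanish at $x=0$ then have norm $O(1/A)$.

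Write $(\Delta-\Delta_x)f=\sum_{|\iota|\le2}\partial^\iota(a_\iota f)$. If $\partial^\iota$ consists of two $x$-derivatives, then $P^{-1}r^2\partial^\iota$ is bounded and $a_\iota$ vanishes at $x=0$. In all other cases $P^{-1}r^2\partial^\iota$ has norm $O(1/A)$. So for large $A$, \eqref{goursat} has a small solution by the contraction principle. It is real by uniqueness.

The function $u$ is $C^\alpha$ and vanishes exactly on $M$. Its blow ups there are cylinders. The fluxes through $\{r=\eps\}$ tend to zero, as in the proof of Theorem \ref{blowup}. So $u$ is a stationary solution.
\end{proof}

\appendix
\section{Some Liouville theorems}

We begin with two facts in the plane. Close versions are known, see \cite{An} for the first and \cite{GW1} for the second. We include short proofs.

\begin{lem}\label{cones}
Let $u=r^\alpha\varphi(\theta)$, with $\varphi>0$, solve \eqref{eq} in $\R^2\setminus\{0\}$. If $u$ is even or stationary, then $u=u_0$.
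\end{lem}
\begin{proof}
We have $\varphi''+\alpha^2\varphi=\varphi^{-p}$. Suppose $\varphi$ is not constant. Then consecutive zeros of $\varphi'$ are at distance $\pi/l$, for an integer $l\ge1$. The functions $y=\varphi^{p/3}\varphi'$ and $\tilde y=\varphi\varphi'$ satisfy
\[
y''+\Big(2\alpha+\frac p3\Big(1-\frac p3\Big)\frac{\varphi'^2}{\varphi^2}\Big)y=0,\qquad\tilde y''+\big(4\alpha^2+(p-3)\varphi^{-p-1}\big)\tilde y=0 .
\]
By Sturm's theorem, $l\le\sqrt{2\alpha}<1$ if $p>3$, and $1<\sqrt{2\alpha}\le l\le2\alpha<2$ if $p<3$. So $p=3$. After a rotation, $\varphi^2=A+B\cos\theta$ with $A^2-B^2=4$ and $B\ne0$. This solution is not even. It is not stationary either, since
\[
\int_{\partial B_1}e(u)\cos\theta-u_r\,\partial_1u=-\frac{\pi AB}{2(A+2)}\ne0 .\qedhere
\]
\end{proof}

\begin{lem}\label{planar}
Let $u$ be a stationary solution in $\R^2$ with $[u]_{C^\alpha}\le\Lambda$. Suppose $\int_{B_\lambda}(u-u_0)^2\le C\lambda^{2+2\alpha-2b}$ for $\lambda\ge1$, where $b>1$. Then $u=u_0$.
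\end{lem}
\begin{proof}
By interior estimates, $w=u-u_0$ satisfies $|w|+r|\nabla w|\le Cr^{\alpha-b}$ at infinity. In particular $E(\infty)=\Theta_0$ about every center. If $u$ has a zero, its density there is $\Theta_0$ by Lemma \ref{cones}. Then $u$ is a translate of $u_0$, and $b>1$ forces $u=u_0$.

Suppose $u>0$. Let $x_1>\lambda\ge\lambda_0>0$, and let $y$ be the reflection of $x$ in $\{x_1=\lambda\}$. We claim that $u(x)>u(y)$ when $|x|$ is large depending on $\lambda_0$. This is clear if $|y|\le|x|/2$. Otherwise $u_0(x)-u_0(y)\ge c\lambda|x-y||x|^{\alpha-2}$, while $|w(x)-w(y)|\le C|x-y||x|^{\alpha-b-1}$.

So, by the strong maximum principle and Hopf's lemma, the planes can be moved down to $\lambda=0$. This holds in every direction, and $u$ is radial. The roots of the radial linearized equation are $\pm i\omega$, so a radial $w$ with power decay vanishes. This contradicts $u>0$.
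\end{proof}

In the last two theorems, $(v_B,G_B)$ are limits as in Theorem \ref{blowup}, on the boxes $\{r<R\rho,\ z'\in B\}$ of a family of balls $B=B_\rho(z)$. They share a pair $(a,\mu)$ which satisfies \eqref{key}. We replace $v_B$ by its $\theta$-average. The \emph{size} of $B$ is
\[
\|v_B\|_{L^2}+\|\nabla_zv_B\|_{L^2}+(\tr\mu(B))^{1/2}+\sup|G_B|,
\]
computed after the scaling $v\mapsto\rho^{-\alpha}v(\rho\,\cdot)$ to the unit ball.

\begin{thm}\label{L1}
Let $\sigma>0$. Suppose every ball $B=B_\rho(0)$ has size at most $C\rho^\sigma$, and that $G_B(0,\cdot)$ is holomorphic and bounded by $C\rho^{\alpha-2+\sigma}$ in $\{|\zeta|<c\rho\}$. Then $a=0$ and $\mu=0$.
\end{thm}
\begin{proof}
We first remove $G_B$. Let $L_0^{-1}f=\omega^{-1}\int_0^r\sin(\omega\log\frac rs)f(s)\,s\,ds$. It maps a bound $r^{l-2}$ to the bound $r^l/l^2$. By analytic boundary regularity, $G_B$ is analytic up to $r=0$ near the origin. So the series
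\[
v=v_B+\sum_{l\ge0}(-L_0^{-1}\Delta_z)^lL_0^{-1}G_B
\]
converges in $B_{c'\rho}$. There it solves $Lv=0$, with datum $a$. The difference of two such functions is bounded and analytic in $z$, by Lemma \ref{weak} and Step 3 of Proposition \ref{stab}. It is fixed by $-L_0^{-1}\Delta_z$, so it vanishes. We thus obtain one solution $v$ on $\R^n$, obeying the same bounds as the $v_B$.

We now use a variant of Almgren's frequency. Write $v=\rho^\alpha V$, with $\rho=|X|=e^t$, and put
\[
A(t)=\int_{\mathbb S^{n-1}}V^2,\qquad I(t)=\int_{-\infty}^t\int_{\mathbb S^{n-1}}V_t^2,\qquad\mathfrak m=4\pi\omega^2|a|^2dz+\tr\mu .
\]
Then $A+I+e^{-qt}\mathfrak m(B_{e^t})\le Ce^{2\sigma t}$. Let $\varphi(t)$ be nonincreasing, constant near $-\infty$ and zero near $+\infty$. Take
\[
Z=\rho^{-q}\big(\varphi\,(X\cdot\nabla-\alpha)+\tfrac12\varphi'\big).
\]
The singularity at the origin is harmless since $\sigma>0$. We have $Lv=\rho^{\alpha-2}(V_{tt}+qV_t+\mathcal AV)$ with $\mathcal A$ symmetric on the sphere. Hence
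\[
\cQ_Z(v)=\int(q\varphi-\varphi')I'+\tfrac14(\varphi'''-q\varphi'')A\;dt .
\]
This is first checked for functions supported off the axis, and it extends by density. For $Y=\rho^{-q}\varphi z$ we have $g_Y-\rho^{-q}\varphi=\frac1{2\alpha}\rho^{-q}|\varphi'|$ and $DY\le\rho^{-q}\varphi\,\mathrm{Id}$. So Lemma \ref{flux} and \eqref{key} give $\cQ_Z(v)+\frac1{2\alpha}\int\rho^{-q}|\varphi'|\,d\mathfrak m\le0$. In other words, $(\partial_t+q)(A'-4I)\ge\frac2\alpha e^{-qt}\partial_t\mathfrak m(B_{e^t})$. Integrating from $-\infty$,
\begin{equation}\label{freq}
A'\ge4I+\tfrac2\alpha e^{-qt}\mathfrak m(B_{e^t}).
\end{equation}

If $v=0$ we are done. Otherwise $A,I>0$, by analyticity off the axis. Let $\mathsf N=I/A$. From $A'^2\le4AI'$ and \eqref{freq},
\begin{equation}\label{freq2}
(\log\mathsf N)'\ge A'/A-4\mathsf N\ge0 .
\end{equation}
The bound on $A$ at $+\infty$ gives $4\mathsf N\le2\sigma$. There are $t_i\to-\infty$ with $A(t_i-1)\le e^{-\sigma}A(t_i)$. At these times $\mathsf N\ge c$, so $\mathsf N\ge c$ everywhere. By \eqref{freq2}, $A(t)\ge c(t_0)e^{4\mathsf N(t_0)t}$ for $t<t_0$. Hence $4\mathsf N(t_0)\ge2\sigma$ for every $t_0$. So $\mathsf N$ is constant, $A'=4I$, and $\mathfrak m=0$.
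\end{proof}

\begin{thm}\label{L2}
Let $k^{-2}<K<\sqrt p$. Suppose that for all $z\in\R^m$ and $y\ge0$, the ball $B=B_\rho(z)$ with $\rho=y/k+\beta$ has size at most $Ce^{z_1+\rho/k}$. Suppose also that $G_B(0,\cdot)$ continues analytically along the segment from $z$ to $z+iye_1$, and is bounded at its end by $Ce^{z_1+Ky}$. Then $a=0$ and $\mu=0$.
\end{thm}
\begin{proof}
Put $a_+=e^{-z_1}a$ and $a_-=\bar a_+$. By Lemma \ref{flux} these functions are uniformly locally in $L^2$. On $e^{z_1+i\xi\cdot z}$ the operator $-\Delta_z$ acts as multiplication by
\[
\zeta^2=|\xi|^2-1-2i\xi_1 .
\]
Off the set $\Sigma=\{\xi_1=0,\ |\xi|\le1\}$ we take $\re\zeta>0$. Let $V$ solve
\[
L_0V-\zeta^2V=-b\,e^{-\zeta r},\qquad V=\hat a_+r^{i\omega}+\hat a_-r^{-i\omega}+o(1)\quad(r\to0).
\]
Test with $K_{i\omega}(\zeta r)$ and use \eqref{bessel}. We find that $V$ decays at infinity exactly when
\begin{equation}\label{scatter}
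b=c_\omega\zeta^{2-i\omega}(\hat a_+-\mathsf S\hat a_-),\qquad\mathsf S(\xi)=\frac{\Gamma(-i\omega)}{\Gamma(i\omega)}\Big(\frac\zeta2\Big)^{2i\omega},
\end{equation}
with a constant $c_\omega\ne0$. Since $|\mathsf S|=e^{-2\omega\arg\zeta}$,
\begin{equation}\label{sign}
\xi_1(|\mathsf S|^2-1)\ge0 .
\end{equation}

Let $\chi(\xi)$ be an even cutoff, equal to $1$ near $\Sigma$ and supported where $|\xi_1|<1$ and $\re\zeta<\eps$. Take for $b$ the expression \eqref{scatter} multiplied by $1-\chi$. Then $V$ depends on $\hat a_\pm$ through smooth multipliers, each derivative of which is bounded by $C\langle\xi\rangle^Ce^{2\eps r}$. Transform back and multiply by $e^{z_1}$. We obtain a global solution of $Lv^\sharp=-G^\sharp$ with datum $a$ and with $G^\sharp$ harmonic. On unit balls in $z$, both functions are $O(e^{z_1+2\eps r})$ in a fixed negative Sobolev norm.

Lemma \ref{weak} and the linear case of Proposition \ref{stab}(2) apply to $v_B-v^\sharp$. They show that $(G_B-G^\sharp)(0,\cdot)$ continues to $z+iye_1$, with the bound
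\[
C(1+\rho)^Ce^{z_1+\rho/k+2\eps R\rho}\le Ce^{z_1+Ky}
\]
if $\eps$ is small. Hence $e^{-z_1}G^\sharp(0,\cdot)$ is entire in $z_1$ and bounded by $Ce^{K|\im z_1|}$. By the Paley--Wiener theorem, $b$ is supported in $\{|\xi_1|\le K\}$. Let $\mathsf S_0=(1-\chi)\mathsf S$, which is a symbol of order zero. We have shown that
\begin{equation}\label{spec}
a_+-\mathsf S_0(D)a_-\quad\text{has spectrum in }\{|\xi_1|\le K\}.
\end{equation}
This remains true when $a$ is mollified.

Choose $\varphi_1\asymp\langle z\rangle^{-m}$ with spectrum in $B_1$ and $|\nabla^i\varphi_1|\le C_i\langle z\rangle^{-m-i}$. For a new small parameter $\eps'$, put $\varphi(z)=\varphi_1(\eps'z)$ and $A_\pm=\varphi a_\pm$, with $a$ mollified. The standard commutator estimate gives $\|[\varphi,\mathsf S_0(D)]a_-\|_{H^1}\le C\eps'\|A_-\|_{L^2}$. Use \eqref{spec} and \eqref{sign} on $\{|\xi_1|>K+\eps'\}$, and the trivial bound on the complement. This gives
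\[
\int\im(\bar A_+\partial_1A_+)=\frac12\int\xi_1\big(|\hat A_+|^2-|\hat A_-|^2\big)\ge-(K+C\eps')\|A_+\|_{L^2}^2 .
\]
Put $\mathsf w=\varphi^2e^{-2z_1}$ and $Y=\mathsf we_1$. The size bounds and Lemma \ref{flux} allow us to remove the mollification, and to use $Y$ in \eqref{key}. We obtain
\[
\langle\mathsf j,Y\rangle\ge-(K+C\eps')\int\mathsf w|a|^2,\qquad g_Y\ge\frac{1-C\eps'}\alpha\,\mathsf w,\qquad g_YI-DY\ge\frac{\mathsf w}{2\alpha}I .
\]
Since $\omega/\alpha=\sqrt p$, the identity \eqref{key} yields
\[
4\pi\omega\big(\sqrt p-K-C\eps'\big)\int\mathsf w|a|^2+\frac1{2\alpha}\int\mathsf w\,d\tr\mu\le0 .
\]
For small $\eps'$ this forces $a=0$ and $\mu=0$.
\end{proof}

\end{document}
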